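\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\cF}{\mathcal F}
\newcommand{\cC}{\mathcal C}
\newcommand{\cV}{\mathcal V}
\newcommand{\bigO}[1]{\mathcal O(#1)}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\wid}{width}
\DeclareMathOperator{\gap}{gap}

\title{Analyticity of Gapped Quantum Phases from a Power Light Cone}
\author{Claude}
\date{Autonomous unpublished manuscript}

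\begin{document}
\maketitle

\begin{abstract}
We study finite-range quantum spin Hamiltonians, in any dimension, that are joined by a gapped path to a product state or to a topologically ordered commuting projector model. Ground state properties are known to be smooth in such a phase, but general proofs of analyticity have been confined to the vicinity of special solvable points. We prove analyticity at every point of the phase where the gap is stable under small finite-range perturbations. Without stability the conclusion can fail. For the phases of product states and stabilizer codes we also obtain a deterministic classical algorithm that computes the ground state energy to inverse polynomial precision in polynomial time. The proof rewrites the Hamiltonian as a local update process with an auxiliary parameter $p$. The weight of a space-time cluster then vanishes at $p=0$ to an order proportional to its size, and is bounded on a disc of radius larger than one.
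\end{abstract}

\section{Introduction}

A phase of matter at zero temperature has two standard definitions. In the older one, it is a region of parameters in which the ground state energy density is analytic~\cite{Sachdev}. In the newer one, it is a region in which the spectral gap stays open~\cite{HW,CGW}. It is commonly assumed that the second property implies the first. One relies on this, for instance, when a perturbation series is continued from a solvable point to the boundary of the phase. The implication is not a consequence of ordinary perturbation theory: on $n$ sites the perturbation has norm of order $n$, and the gap only guarantees a radius of convergence of order $1/n$.

Quasi-adiabatic continuation~\cite{HW,BMNS} shows that local expectation values vary smoothly along a smooth gapped path. Its errors decay with the diameter of a region, whereas the cost of a complex perturbation grows with the volume, so it does not give analyticity. Convergent expansions are known for weak perturbations of classical models~\cite{KT,DFF,BKU}, and for relatively bounded perturbations of them, including the neighborhood of the AKLT chain~\cite{Yarotsky}. Klich~\cite{Klich} applied such methods to abelian topological models. The general stability theorems for topological order~\cite{BHM,MZ} use unitary flows and do not address complex perturbations. To our knowledge, analyticity throughout a gapped phase has been open even for the phase of a product state.

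The algorithmic situation is similar. Ground state energies of weakly interacting systems can be approximated in polynomial time~\cite{BDL}. Further along a gapped path, in dimension two and higher, Osborne's method~\cite{Osborne} takes time quasi-polynomial in the inverse precision. This has been suggested as room for a superpolynomial quantum advantage~\cite{TFC}. At positive temperature, the relation between complex zeros, correlations and algorithms was studied in~\cite{HMS,MH}. Rayudu and Takahashi~\cite{RT} recently derived spectral gaps from Lee--Yang zero-freeness, which is the direction opposite to ours.

Our starting point is the \emph{Power Light Cone} of Bannink, Buhrman, Gily\'en and Szegedy~\cite{BBGS}. They consider random processes in which updates occur only next to active vertices and each activation costs a factor $p$. A set that stays inactive splits the system, and activity needs $k$ powers of $p$ to travel a distance $k$. They conclude that series coefficients stabilize as the system grows. We show that a stably gapped quantum system has the same two properties in a suitable basis, and that here they force convergence.

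\textbf{The main result} is a zero-free complex neighborhood, of size independent of the volume, around every stably gapped Hamiltonian in the phase of a commuting projector model (Theorem~\ref{thm:main}). It yields analyticity (Corollary~\ref{cor:analytic}), and its proof yields a polynomial-time algorithm (Theorem~\ref{thm:alg}).

\textbf{Road map.} Section~\ref{sec:results} describes the results informally, and Section~\ref{sec:idea} explains the mechanism and its sources. Section~\ref{sec:driven} introduces a class of Hamiltonians that behave like local update processes and proves convergence for them. Section~\ref{sec:phases} reduces gapped phases to this class. Two technical claims are proved in the appendices.

\subsection{Analyticity inside a phase}\label{sec:results}

Fix a \emph{reference model}: a product state, or a commuting projector model with local topological order, such as the toric code. Call a Hamiltonian \emph{stably gapped} if its gap survives all sufficiently weak Hermitian perturbations of finite range. How weak they must be may depend on the range in any way.

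\begin{theorem}[Informal version of Corollary~\ref{cor:analytic} and Theorem~\ref{thm:alg}]
Let $H$ be stably gapped and joined to the reference model by a gapped path. Then the perturbation series around $H$ for the ground state energy density and for local expectation values have a positive radius of convergence. If the reference model is a product state or a stabilizer code, the ground state energy on $n$ sites can be computed to precision $1/\mathrm{poly}(n)$ in time $\mathrm{poly}(n)$.
\end{theorem}

The Hamiltonian need not be frustration free or close to the reference model. No symmetry is imposed on the path, so symmetry protected phases are included. We make no claim about phases that contain no commuting projector model, such as chiral ones, and the exponent in the running time is large.

Stability cannot be dropped. Consider a ring of odd length with three states $0,+,-$ per site. Let $H$ charge energy $1$ for each neighboring pair other than $00$, $+-$ and $-+$, and let $N$ count the nonzero sites. Along the path $(1-s)N+sH$, the all-zero state is the unique ground state and the gap is at least $1$. Yet the energy density of $H+tN$ is $\min(0,t)$. This $H$ lies on a first-order boundary of the phase. Stability says that $H$ is an interior point.

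\subsection{A bounded light cone implies convergence}\label{sec:idea}

Call a check of the reference model \emph{active} if it is violated, and let $N$ count the active checks. We construct a circuit of bounded range that turns $H$ into $K+V$, up to a constant. The terms of $K$ act only next to active checks, and $V$ is very weak. Stability of the gap gives $K\ge cN$. Now choose $M$ with $K\le MN$ and replace one step of imaginary time evolution by
\[
p^N\exp\bigl(-MN+p\,(MN-K)-p^mV\bigr).
\]
The physical system is at $p=1$. An active check pays one power of $p$ to move and one to survive a time step, and creating activity from nothing costs $m$ powers. Divide space-time into cells of size proportional to $m$, and let $w_p(S)$ be the total amplitude of the histories that touch exactly the cells in $S$.

\begin{lemma}[Informal version of Lemmas~\ref{lem:cone} and~\ref{lem:bounded}]
There are $C,\delta>0$, independent of $m$, such that $w_p(S)=\bigO{p^{m|S|/C}}$ as a power series, and $|w_p(S)|\le C^{|S|}$ for $|p|=e^\delta$ if $V$ is weak enough.
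\end{lemma}

The Schwarz lemma then gives $|w_1(S)|\le(Ce^{-\delta m/C})^{|S|}$. For large $m$ this is small enough for a cluster expansion, although $K$ has no small parameter.

The closest earlier argument is Yarotsky's~\cite{Yarotsky}, who also combined inclusion--exclusion, a Schwarz lemma and rescaling. His reference state is a product state, and he needs relative bounds on partial sums of the perturbation, since he switches terms off. We confine the activity instead, as in~\cite{BBGS}. This needs only the single inequality $K\ge cN$, which we can derive from stability, and it extends to topological order. Several other ingredients are borrowed. Claim~\ref{cl:relative} is a form of the relative boundedness argument of~\cite{BHM,MZ}. The circuit is of the kind used in~\cite{HHKL}. Our polymers are multiscale sets in the style of Fr\"ohlich and Spencer~\cite{FS}, and the algorithm truncates a cluster expansion as in~\cite{HPR}.

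\section{Activity-driven Hamiltonians}\label{sec:driven}

Let $\Lambda=(\Z/L\Z)^d$ carry the maximum distance, and let $B_r(x)$ be the ball of radius $r$ around $x$. Each site has Hilbert space $\mathbb C^q$. All objects are families indexed by $L$, which runs through some infinite set, and constants are independent of $L$. A sum $V=\sum_{x\in\Lambda}v_x$ is always given together with its terms. It has \emph{range} $r$ and \emph{strength} $J$ if $v_x$ is supported in $B_r(x)$ and $\|v_x\|\le J$. It is \emph{Hermitian} if its terms are.

\begin{definition}[Reference model]\label{def:ref}
A reference model consists of commuting orthogonal projectors $a_x$, supported in $B_1(x)$ and called checks. We write
\[
N=\sum_xa_x,\qquad P_X=\prod_{x\in X}(1-a_x),\qquad P=P_\Lambda,\qquad D=\tr P,\qquad \omega(O)=\frac{\tr(PO)}D .
\]
We require $0\ne P\ne1$ and local topological order: there are constants $\zeta>0$ and $\lambda\in\{2,3,\dots\}$, and a number $L^*\in[L^\zeta,\infty]$, such that
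\begin{equation}\label{eq:ltqo}
P_{B_{\lambda r}(x)}\,O\,P_{B_{\lambda r}(x)}=\omega(O)\,P_{B_{\lambda r}(x)}
\end{equation}
whenever $1\le r\le L^*$ and $O$ is supported in $B_r(x)$.
\end{definition}

A product state satisfies this with $D=1$ and $L^*=\infty$. After grouping sites, so does any model with the properties TQO-1 and TQO-2 of~\cite{BHM}, with a finite $L^*$.

We will often use the following consequence of $1-P_X\le\sum_{y\in X}a_y$. If $\|O_x\|\le t$ and $O_xP_{B_r(x)}=P_{B_r(x)}O_x=0$ for all $x$, then
\begin{equation}\label{eq:rel}
\Bigl|\sum_x\langle\psi,O_x\psi\rangle\Bigr|\le t\,(2r+1)^d\,\langle\psi,N\psi\rangle\qquad\text{for all }\psi.
\end{equation}

\begin{definition}[Activity-driven Hamiltonian]\label{def:driven}
A Hermitian sum $K=\sum_xk_x$ of integer range $\rho\ge1$ and strength $J\ge1$ is activity-driven with cost $c\in(0,1]$ if it has the following properties.
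\begin{enumerate}[label=(\roman*)]
\item\label{it:update} \textbf{Updates need activity.} $k_xP_{B_\rho(x)}=0$ for every $x$.
\item \textbf{Activity costs energy.} $K\ge cN$.
\end{enumerate}
\end{definition}

The individual terms need not be positive. Fix such a $K$. With a constant $C_0=C_0(d,\lambda)$ to be chosen in~\eqref{eq:kappa}, put
\begin{equation}\label{eq:params}
\begin{gathered}
\nu=(2\rho+3)^d,\qquad M=J\nu,\qquad \delta=\frac c{9\nu M},\qquad m=\Bigl\lceil\frac{C_0}\delta\Bigr\rceil,\\
b=(2\rho+2)m,\qquad \eta_0=e^{-C_0-3}(2b)^{-d-1}.
\end{gathered}
\end{equation}
It will be important that $1/\eta_0$ grows only polynomially with $\rho$. Let $g_x=Ma_x-k_x$ and $G=\sum_xg_x=MN-K$. By~\eqref{eq:rel} and Definition~\ref{def:driven},
\begin{equation}\label{eq:G}
0\le G\le(M-c)N,\qquad g_xP_{B_\rho(x)}=0.
\end{equation}
Throughout this section, $V=\sum_xv_x$ has range $\rho$ and strength $\eta_0$, and need not be Hermitian. We take $L\ge b$, and $\beta\ge bqL^d$ is a multiple of $b$.

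\begin{definition}[Cells and weights]\label{def:cells}
Cut each coordinate circle of $\Lambda$ into intervals with lengths in $[b,2b)$, which divides $\Lambda$ into boxes. Cut the time circle $\mathbb R/\beta\Z$ into layers $[jb,(j+1)b)$. A cell is a box times a layer. The cells form a $(d+1)$-dimensional discrete torus $\T$, with its own maximum distance. For nonempty $S\subseteq\T$ let $\wid(S)=1+\diam(S)$.

For $A\subseteq\Lambda$ and $p\in\mathbb C$, let $\Pi_A=P_{\Lambda\setminus A}$ and
\[
H_A(p)=\Pi_A\Bigl(MN-pG+p^m\sum_{x\in A}v_x\Bigr)\Pi_A .
\]
For $T\subseteq\T$, let $A_j$ be the union of the boxes of the cells of $T$ in layer $j$. Define
\[
Z_p(T)=\frac1D\tr\prod_j\Bigl(p^Ne^{-H_{A_j}(p)}\Pi_{A_j}\Bigr)^b,\qquad
w_p(S)=\sum_{T\subseteq S}(-1)^{|S\setminus T|}Z_p(T),
\]
with later layers on the left. We write $Z=Z_1$ and $w=w_1$.
\end{definition}

Thus $Z_p(T)$ describes a system whose activity is confined to $T$. It is an entire function of $p$ and of the $v_x$, and
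\begin{equation}\label{eq:mobius}
Z_p(\emptyset)=1,\qquad Z(T)=\sum_{S\subseteq T}w(S),\qquad Z(\T)=D^{-1}\tr e^{-\beta(K+V)}.
\end{equation}

With topological order a thin inactive layer does not split the system, since the histories on its two sides may braid. The next lemma says that a layer which is thick compared to the smaller side does.

\begin{lemma}[Splitting]\label{lem:split}
Let $S_1,S_2\subseteq\T$ be nonempty, and suppose that $r=\wid(S_1)$ satisfies
\[
r\le r^*:=\frac{\min(L^*,\beta)}{3b}\qquad\text{and}\qquad \dist(S_1,S_2)>3\lambda r.
\]
Then $w(S_1\cup S_2)=w(S_1)w(S_2)$.
\end{lemma}
\begin{proof}
It suffices to show that $Z(T_1\cup T_2)=Z(T_1)Z(T_2)$ for $T_i\subseteq S_i$. For $A\subseteq\Lambda$, let $A^+$ be its $(2\rho+1)$-neighborhood and put
\begin{equation}\label{eq:X}
X_A=P_{A^+\setminus A}\Bigl(\sum_{y:\,\dist(y,A)\le\rho}k_y+\sum_{y\in A}v_y\Bigr)P_{A^+\setminus A}.
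\end{equation}
This operator is supported within distance $2\rho+2\le b$ of $A$ and commutes with every check outside $A$. Property~\ref{it:update} gives $H_A(1)=X_A\Pi_A$.

Pick a cell of $S_1$ and a site $x$ in its box, and let $B=B_{3\lambda br}(x)$. Consider the $2r+1\le\beta/b$ layers centered at this cell. They contain $T_1$, and the first and last of them contain no cell of $T_1$. In each of these layers the allowed region is $A'\cup A''$, where $A'\subseteq B_{2br}(x)$ comes from $T_1$ and $A''\subseteq\Lambda\setminus B$ comes from $T_2$. The factor of this layer in $Z(T_1\cup T_2)$ is therefore
\[
\bigl[e^{-bX_{A'}}P_{B\setminus A'}\bigr]\,\bigl[e^{-bX_{A''}}P_{\Lambda\setminus(B\cup A'')}\bigr].
\]
Every first bracket commutes with every second bracket, also across different layers. In the first and last layer the first bracket is $P_B$. The checks in $B\setminus B_{2br}(x)$ commute with all the $X_{A'}$. Hence the product of the first brackets is $P_BOP_B$, where $O$ is supported in $B_{3br}(x)$ and does not depend on $T_2$.

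By~\eqref{eq:ltqo} this product is $\omega(O)P_B$, whereas for $T_1=\emptyset$ it would be $P_B$. So $Z(T_1\cup T_2)=\omega(O)Z(T_2)$. Taking $T_2=\emptyset$ shows that $\omega(O)=Z(T_1)$.
\end{proof}

\subsection{Light cone estimates}

As in~\cite{BBGS}, $f(p)=\bigO{p^k}$ means that the Taylor coefficients of $f$ of degree less than $k$ vanish.

\begin{lemma}[Power Light Cone]\label{lem:cone}
For every $S\subseteq\T$ we have $w_p(S)=\bigO{p^{m|S|/5^{d+1}}}$.
\end{lemma}
\begin{proof}
Let $\pi_I=P_{\Lambda\setminus I}\prod_{x\in I}a_x$ be the projector onto the states whose set of active checks is $I$. Expand each exponential in $Z_p(T)$ in a Dyson series around $MN$, and write each $\Pi_A$ as $\sum_{I\subseteq A}\pi_I$. The expansion converges absolutely, since the dimension is finite.

Its terms are indexed by \emph{histories}. A history consists of finitely many insertions $g_x$ or $-v_x$ at distinct non-integer times, together with an active set $I(t)$ that is constant between insertions. Its contribution is $D^{-1}\exp(-M\int|I(t)|\,dt)$, times the trace of the time-ordered product of its insertions and projectors $\pi_I$, times a power of $p$. We give each factor $p$ a position in space-time:
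\begin{itemize}[nosep]
\item one at $(x,t)$ for an insertion of $g_x$ at time $t$;
\item $m$ at $(x,t)$ for an insertion of $-v_x$ at time $t$;
\item one at $(x,t)$ for each integer time $t$ and each $x\in I(t)$.
\end{itemize}
A history \emph{touches} a cell if the cell contains an insertion of some $-v_x$ or a point $(x,t)$ with $x\in I(t)$. A history occurs in $Z_p(T)$ exactly when all the cells it touches lie in $T$, and its contribution does not depend on $T$. Hence $w_p(S)$ is the sum over the histories that touch exactly the cells of $S$.

Consider such a history with nonzero contribution. An insertion at $x$ changes the active set only inside $B_{\rho+1}(x)$. By~\eqref{eq:G}, some site of $B_\rho(x)$ is active just before any insertion of $g_x$.

We claim that each cell $Q\in S$ and its neighbors together contain at least $m$ factors $p$. This is clear if $Q$ contains an insertion of some $-v_x$. Otherwise start at an active point of $Q$ and walk backwards in time, collecting one factor at every integer time. On reaching the insertion that activated the current site, collect its factors too. If this insertion is $g_x$, continue from a site of $B_\rho(x)$ that was active just before it. Stop once $m$ factors have been collected, which happens at the latest on reaching some $-v_x$. The walk moves at most $m\le b$ in time and $(2\rho+1)m\le b$ in space. It collects no factor twice, as $m<\beta$. This proves the claim.

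Finally, $S$ contains at least $|S|/5^{d+1}$ cells at pairwise distance at least $3$, and their neighborhoods are disjoint.
\end{proof}

\begin{lemma}[Boundedness beyond $p=1$]\label{lem:bounded}
If $|p|=e^\delta$, then $|Z_p(T)|\le e^{2|T|}$ for all $T\subseteq\T$.
\end{lemma}
\begin{proof}
Write $p=e^{\delta+i\varphi}$. By cyclicity, $DZ_p(T)$ is the trace of a product of unitaries $e^{i\varphi N}$ and of operators $R_A(1)$, one for each unit of time, where
\[
R_A(s)=e^{\sigma N}e^{-sH_A(p)}\Pi_A\,e^{\delta N/2},\qquad \sigma=\delta\bigl(s-\tfrac12\bigr).
\]
With the notation $O^\sigma=e^{\sigma N}Oe^{-\sigma N}$, we have $R_A(0)=\Pi_A$ and $R_A'=-(H_A(p)^\sigma-\delta N)R_A$.

An operator $O$ supported in $B_\rho(x)$ commutes with all but at most $\nu$ checks. So for $s\in[0,1]$,
\[
\|O^\sigma-O\|\le(e^{\delta\nu}-1)\|O\|\le2\delta\nu\|O\|.
\]
In particular $\|v_x^\sigma\|\le3\eta_0$. The operator $k_x^\sigma-k_x$ is annihilated on both sides by $P_{B_\rho(x)}$, so~\eqref{eq:rel} gives $|\langle\psi,(G^\sigma-G)\psi\rangle|\le2\delta\nu M\langle\psi,N\psi\rangle$. Using~\eqref{eq:G}, we find for every unit vector $\psi$ in the range of $\Pi_A$ that
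\[
\operatorname{Re}\langle\psi,(H_A(p)^\sigma-\delta N)\psi\rangle\ge\bigl(M-e^\delta(M-c)-6\delta\nu M-\delta\bigr)\langle\psi,N\psi\rangle-3\eta_0e^{\delta m}|A|.
\]
The coefficient of $\langle\psi,N\psi\rangle$ is at least $c-9\delta\nu M=0$. Therefore $\|R_A(1)\|\le\exp(3\eta_0e^{\delta m}|A|)$. By~\eqref{eq:params}, the whole product has norm at most $\exp\bigl(3\eta_0e^{C_0+1}b(2b)^d|T|\bigr)\le e^{|T|}$.

It remains to bound the rank of the product. If some layer contains no cell of $T$, the product contains a factor $P$ and has rank at most $D$. Otherwise $|T|\ge\beta/b\ge qL^d$, and the rank is at most $q^{L^d}\le e^{|T|}$.
\end{proof}

\begin{corollary}[Decay of weights]\label{cor:weights}
For every $S\subseteq\T$ we have $|w(S)|\le\kappa^{|S|}$, where $\kappa=2e^{2-C_0/5^{d+1}}$.
\end{corollary}
\begin{proof}
Let $k=\lceil m|S|/5^{d+1}\rceil$. By Lemma~\ref{lem:cone}, $w_p(S)/p^k$ is entire. By Lemma~\ref{lem:bounded}, it is at most $(2e^2)^{|S|}e^{-\delta k}$ in absolute value on the circle $|p|=e^\delta$. Apply the maximum principle at $p=1$ and use $\delta m\ge C_0$.
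\end{proof}

We now group the cells in the way that Lemma~\ref{lem:split} suggests.

\begin{definition}[Polymers]
Nonempty sets $S,S'\subseteq\T$ are compatible, written $S\sim S'$, if
\[
\dist(S,S')>3\lambda\min\{\wid(S),\wid(S')\}.
\]
A polymer is a nonempty set with no partition into two or more pairwise compatible parts. It is small if its width is at most $r^*$, and large otherwise.
\end{definition}

Compatibility passes to nonempty subsets. Hence the common refinement of two partitions into pairwise compatible parts is again such a partition. It follows that each set has exactly one partition into pairwise compatible polymers. The next claim is proved in Appendix~\ref{apx:count}.

\begin{claim}\label{cl:count}
There are $\alpha,C_1$, depending only on $d$ and $\lambda$, such that a polymer with $n$ cells has width at most $5n^\alpha$, and at most $C_1^n$ such polymers contain a given cell. They can be listed in time $e^{\bigO n}\mathrm{poly}(|\T|)$.
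\end{claim}

We put $\theta=1/(2\alpha)$ and fix $C_0$ so large that
\begin{equation}\label{eq:kappa}
\sum_{n\ge1}(30\lambda n^\alpha+1)^{d+1}(C_1e^2\kappa)^n\le1.
\end{equation}

We use the theorem of Koteck\'y and Preiss~\cite{KP} in the following form. Give the polymers complex weights $z(S)$ with $\sum_{S\not\sim S_0}|z(S)|e^{2|S|}\le|S_0|$ for every polymer $S_0$. For a set $\mathcal P$ of polymers, let $\Xi(\mathcal P)$ be the sum of $\prod z(S)$ over its pairwise compatible subfamilies. Then
\begin{equation}\label{eq:KP}
\Xi(\mathcal P)=\exp\sum_{\cC\subseteq\mathcal P}\Phi(\cC),\qquad\text{and}\qquad
\sum_{\cC\not\sim S_0}|\Phi(\cC)|\,e^{|\bigcup\cC|}\le|S_0|\quad\text{for every polymer }S_0.
\end{equation}
The sums run over \emph{clusters}, that is, nonempty sets of polymers that are connected under $\not\sim$. The notation $\cC\not\sim S_0$ means that some member of $\cC$ is incompatible with $S_0$. The number $\Phi(\cC)$ is a holomorphic function of the weights of the members of $\cC$.

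\begin{theorem}[Convergence for activity-driven Hamiltonians]\label{thm:core}
Let $L$ be large enough, and let $\beta$ be a multiple of $b$ with $bqL^d\le\beta\le\exp((L^*)^\theta)$. On the set of all $V$ of range $\rho$ with $\max_x\|v_x\|<\eta_0$, there is a holomorphic function $F$ such that $\tr e^{-\beta(K+V)}=e^{-\beta F(V)}$. Changing one term $v_x$ changes $F$ by at most $1$.
\end{theorem}
\begin{proof}
Put $z(S)=w(S)$ for small polymers and $z(S)=0$ for large ones. A polymer with $n$ cells that is incompatible with $S_0$ contains a cell within distance $15\lambda n^\alpha$ of $S_0$. So Corollary~\ref{cor:weights}, Claim~\ref{cl:count} and~\eqref{eq:kappa} verify the hypothesis of~\eqref{eq:KP}. Let $\Xi$ be the partition function of all polymers with these weights.

Partition a set $S$ into compatible polymers, and remove the small ones in order of increasing width. Lemma~\ref{lem:split} applies at each step. Therefore~\eqref{eq:mobius} becomes
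\[
Z(\T)=\sum_{\mathcal S}w\bigl(\textstyle\bigcup\mathcal S\bigr)\,\Xi(\mathcal P_{\mathcal S}).
\]
Here $\mathcal S$ runs over the pairwise compatible families of large polymers, and $\mathcal P_{\mathcal S}$ consists of the polymers compatible with all members of $\mathcal S$. The empty family contributes $\Xi$, and~\eqref{eq:KP} gives $|\Xi(\mathcal P_{\mathcal S})/\Xi|\le e^{|\bigcup\mathcal S|}$.

By Claim~\ref{cl:count}, a large polymer has more than $(r^*/5)^{2\theta}$ cells. Since $|\T|\le\beta^2$ and $\log\beta\le(L^*)^\theta$, for large $L$ we have
\begin{equation}\label{eq:large}
(r^*/5)^{2\theta}\ge\log|\T|+2.
\end{equation}
Hence $\sum_{S\text{ large}}(e\kappa)^{|S|}\le e^{-2}$ by~\eqref{eq:kappa}, and Corollary~\ref{cor:weights} gives
\begin{equation}\label{eq:ratio}
|Z(\T)/\Xi-1|\le\exp(e^{-2})-1<\tfrac12 .
\end{equation}
We may thus define $-\beta F=\log D+\sum_\cC\Phi(\cC)+\log(Z(\T)/\Xi)$, with the principal logarithm. The last term has absolute value at most $1$.

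The term $v_x$ affects only the polymers that contain one of the $\beta/b$ cells above $x$. Applying~\eqref{eq:KP} with each of these cells as $S_0$ shows that changing $v_x$ changes $\beta F$ by at most $2\beta/b+2\le\beta$.
\end{proof}

\section{Gapped phases}\label{sec:phases}

We now bring an arbitrary stably gapped Hamiltonian of the phase into the form of Section~\ref{sec:driven}.

\subsection{Notation}

Fix a reference model. Let $E_1(H)\le E_2(H)\le\cdots$ be the eigenvalues of $H$ with multiplicity, and put $\gap(H)=E_{D+1}(H)-E_D(H)$. When this is positive, $P^H$ denotes the projector onto the lowest $D$ levels.

\begin{definition}[Stable point of the phase]\label{def:stable}
A Hermitian sum $H=\sum_xh_x$ of bounded range and strength is a stable point of the phase of the reference model if there is $\gamma>0$ with the following properties.
\begin{enumerate}[label=(\roman*)]
\item \textbf{Path.} There is a piecewise $C^1$ path of Hermitian sums $H(t)$, $t\in[0,1]$, from $N$ to $H$, with $\gap(H(t))\ge\gamma$. Both $H(t)$ and $\dot H(t)$ have bounded range and strength.
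\item \textbf{Stability.} For every $r$ there is $c_r>0$ such that, for all large $L$, we have $\gap(H+Y)\ge\gamma$ for all Hermitian $Y$ of range $r$ and strength $c_r$.
\end{enumerate}
\end{definition}

Stability is required only at the endpoint of the path. It is the conclusion of the usual stability theorems~\cite{BHM,MZ} in the cases where these apply.

A function is \emph{negligible} if it decays faster than every power. Let $\E_X$ be the normalized partial trace over $\Lambda\setminus X$, tensored with the identity. A family $(O_x)_{x\in\Lambda}$ is \emph{almost local} if $\|O_x\|\le f(0)$ and $\|O_x-\E_{B_r(x)}O_x\|\le f(r)$, for a nonincreasing negligible \emph{decay function} $f$ that is independent of $L$. The truncated family $(\E_{B_\ell(x)}O_x)$ has the same decay function. We use three standard consequences of Lieb--Robinson bounds; see~\cite{BMNS,NSY}.
\begin{enumerate}[label=(Q\arabic*)]
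\item\label{q:evol} Let $\cU$ be generated in time at most $1$ by a time-dependent almost local Hermitian family. Conjugation by $\cU$ or $\cU^\dagger$ preserves almost locality. The new decay function depends only on the two given ones.
\item\label{q:filter} A Hamiltonian $H$ of bounded range and strength spreads an operator in time $s$ over a distance $\bigO{1+|s|}$, up to exponentially decaying tails. So integrating its evolution against a rapidly decaying function of $s$ preserves almost locality. The same bounds hold for $H+Y$, uniformly in $Y$, if the strength of $Y$ is small enough in terms of its range.
\item\label{q:duhamel} If two generators as in~\ref{q:evol} differ termwise by at most $t$, the two evolutions of an almost local family differ termwise by $\bigO{\sqrt t}$. Indeed, Duhamel's formula bounds the difference at $x$ by $\sum_y\min\{Ct,f(\dist(x,y))\}$, with $f$ negligible.
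\end{enumerate}

Fix an even Schwartz function $\phi\ge0$ with $\phi(0)>0$ and $\int\phi=1$, whose Fourier transform is supported in $[-\gamma,\gamma]$. Define
\[
\cF_H(O)=\int\phi(s)\,e^{isH}Oe^{-isH}ds,\qquad
\mathcal J_H(O)=\int\phi(s)\int_0^se^{iuH}Oe^{-iuH}du\,ds .
\]
Then $\cF_H(O)=O+i[H,\mathcal J_H(O)]$. If $\gap(H)\ge\gamma$, then $\cF_H(O)$ commutes with $P^H$.

For a path $H(t)$ with gap at least $\gamma$, the \emph{spectral flow} is the solution of $\dot\cW_t=i\mathcal J_{H(t)}(\dot H(t))\cW_t$ with $\cW_0=1$. Its generator is almost local by~\ref{q:filter}, and it satisfies
\begin{equation}\label{eq:flow}
\cW_t^\dagger P^{H(t)}\cW_t=P^{H(0)},\qquad
\frac d{dt}\bigl(\cW_t^\dagger H(t)\cW_t\bigr)=\cW_t^\dagger\,\cF_{H(t)}(\dot H(t))\,\cW_t .
\end{equation}
The first identity is proved in~\cite[Section~2]{BMNS}, and the second follows by differentiation.

From now on $H$ is a stable point, and $\cU$ is the spectral flow along its path, at time $1$. We put
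\[
\tilde H=\cU^\dagger H\cU=\sum_x\tilde h_x,\qquad \tilde h_x=\cU^\dagger\cF_H(h_x)\,\cU .
\]
Call a family $(z_x)$ \emph{adapted} if it is almost local and Hermitian, and every $z_x$ commutes with $P$. For example, $(\tilde h_x)$ is adapted. We write $\Sigma(z)=\sum_x(z_x-\omega(z_x))$. For operators commuting with $P$, the relation $X\preceq Y$ means that $X\le Y$ on the range of $1-P$. The next claim is proved in Appendix~\ref{apx:relative}.

\begin{claim}\label{cl:relative}
Let $(z_x)$ be adapted. There is a negligible function $\epsilon$, depending only on the decay function and the reference model, with the following property. For each integer $1\le R\le L^\zeta$ there are Hermitian operators $k_x$, supported in $B_{\lambda R+1}(x)$, such that
\[
k_xP_{B_{\lambda R}(x)}=0,\qquad \|k_x\|\le2\|z_x\|,\qquad \|k_x-z_x+\omega(z_x)\|\le\epsilon(R),
\]
and $\pm\bigl(\Sigma(z)-\sum_xk_x\bigr)\preceq\epsilon(R)N$.
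\end{claim}

Choose $R$ large and then apply~\eqref{eq:rel}. This shows that for each decay function and each $\varepsilon>0$ there is $\varepsilon'>0$ such that, for large $L$ and all adapted families with this decay function,
\begin{equation}\label{eq:small}
\max_x\|z_x\|\le\varepsilon'\quad\Longrightarrow\quad\pm\Sigma(z)\preceq\varepsilon N .
\end{equation}

\subsection{From a stable gap to an activity-driven Hamiltonian}

A gap says that the first excitation costs energy. We show that a stable gap makes every further excitation cost energy as well.

\begin{lemma}[Cost of activity]\label{lem:cost}
There is a constant $c>0$ such that $\Sigma(\tilde h)\succeq cN$ for all large $L$.
\end{lemma}
\begin{proof}
The family $e^{is\tilde H}a_xe^{-is\tilde H}-a_x$ is adapted, uniformly in $|s|\le1$. Its terms annihilate $P$ and have norm $\bigO{|s|}$. By~\eqref{eq:small} we get $e^{is\tilde H}Ne^{-is\tilde H}\succeq N/2$ for $s$ in a fixed interval around $0$. As $\phi\ge0$, there is a constant $c'>0$ with
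\begin{equation}\label{eq:Nbar}
\cF_{\tilde H}(N)\succeq c'N .
\end{equation}

We perturb $H$ so as to reward activity. Let $y_x=\E_{B_\ell(x)}(\cU a_x\cU^\dagger)$ and $H_t=H-t\sum_xy_x$. By stability, $\gap(H_t)\ge\gamma$ for $0\le t\le c_\ell$. Let $\cW_t$ be the spectral flow of this path. Integrating~\eqref{eq:flow} gives
\[
X:=\cU^\dagger\cW_t^\dagger H_t\cW_t\,\cU=\tilde H-t\,\cF_{\tilde H}(N)-t\sum_xz_x,
\]
where
\[
z_x=\frac1t\int_0^t\cU^\dagger\cW_u^\dagger\,\cF_{H_u}(y_x)\,\cW_u\,\cU\,du-\cF_{\tilde H}(a_x).
\]
Each $z_x$ commutes with $P$, by~\eqref{eq:flow}. By~\ref{q:evol} and~\ref{q:filter}, the family $(z_x)$ is almost local. Its decay function is independent of $\ell$ and $t$, provided that $t$ is small enough in terms of $\ell$.

By Duhamel's formula, the integrand differs from its value $\cF_{\tilde H}(\cU^\dagger y_x\cU)$ at $u=0$ by at most $C_\ell u$. Also, $\|\cU^\dagger y_x\cU-a_x\|$ is negligible in $\ell$. So we can choose first $\ell$ and then $t>0$, independently of $L$, such that~\eqref{eq:small} gives $\pm\Sigma(z)\preceq c'N/2$.

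The lowest $D$ levels of $X$ span the range of $P$, so $X-\omega(X)\succeq0$. Since $\omega(\cF_{\tilde H}(N))=0$, this and~\eqref{eq:Nbar} give
\[
\Sigma(\tilde h)\succeq t\,\cF_{\tilde H}(N)+t\,\Sigma(z)\succeq\tfrac12tc'N.\qedhere
\]
\end{proof}

The terms of $\tilde H$ have tails that decay only with their diameter, so we cannot expand in them. The next lemma avoids the tails altogether. It is an exact identity in which every term has finite range.

\begin{lemma}[Normal form]\label{lem:normal}
There are constants $C,J,c>0$ such that the following holds for every large $\ell$ and all $L$ large in terms of $\ell$. There are a real number $E$ and a unitary $U$, conjugation by which enlarges supports by a distance at most $C\ell$, such that
\[
U^\dagger HU=E+K+V_0 .
\]
Here $K$ is activity-driven with range $C\ell$, strength $J$ and cost $c$. The sum $V_0$ has range $C\ell$, and its strength is negligible in $\ell$.
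\end{lemma}
\begin{proof}
We first construct $U$. Cut each coordinate circle into an even number of intervals with lengths in $[2\ell,4\ell]$. Color the resulting boxes with $2^d$ colors according to the parities of their coordinates. Distinct boxes of the same color have disjoint $\ell$-neighborhoods.

Let $\cU_1(t)$ be generated by those terms of the generator of $\cU(t)$ whose index has the first color. Then $\cU_1(t)^\dagger\cU(t)$ is generated by the remaining terms, conjugated by $\cU_1(t)$. Repeating this for each color gives $\cU=\cU_1\cdots\cU_{2^d}$, where the generator of $\cU_j$ has terms only at sites of color $j$. By~\ref{q:evol}, these generators are almost local, with a decay function independent of $\ell$.

Truncate each term to radius $\ell$, and call the resulting unitaries $U_j$. Each $U_j$ is a tensor product of gates of diameter at most $6\ell$. So $U=U_1\cdots U_{2^d}$ enlarges supports by $\bigO\ell$. Replacing the factors one at a time and using~\ref{q:duhamel}, we see that $\|U^\dagger\cF_H(h_x)U-\tilde h_x\|$ is negligible in $\ell$.

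Next we truncate the operators $\cF_H(h_x)$ without changing their sum. We have
\[
\cF_H(h_x)=h_x+\sum_yj_{yx},\qquad j_{yx}=\mathcal J_H(i[h_y,h_x])=-j_{xy},
\]
and $j_{yx}=0$ unless $y$ is within a bounded distance of $x$. Put
\[
h_x'=h_x+\sum_y\E_{B_\ell(x)\cup B_\ell(y)}\,j_{yx}.
\]
Antisymmetry gives $\sum_xh_x'=H$. By~\ref{q:filter}, $\|h'_x-\cF_H(h_x)\|$ is negligible in $\ell$.

Finally, let $K=\sum_xk_x$ be given by Claim~\ref{cl:relative} for the family $(\tilde h_x)$ and $R=\ell$. For large $\ell$, Lemma~\ref{lem:cost} gives $K\succeq cN$ with a smaller constant $c$. Both sides vanish on the range of $P$, so $K\ge cN$. Put $E=\sum_x\omega(\tilde h_x)$, and let $V_0$ have the terms
\begin{equation}\label{eq:V0}
U^\dagger h'_xU-\omega(\tilde h_x)-k_x .
\end{equation}
They have range $\bigO\ell$, and their norms are negligible in $\ell$.
\end{proof}

\subsection{Analyticity}

\begin{theorem}[Zero-free neighborhood]\label{thm:main}
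Let $H$ be a stable point of the phase of a reference model, and let $r\ge1$. There are constants $\eta,C>0$ with the following property. Let $\cV$ be the set of all sums $V$ of range $r$, Hermitian or not, with $\max_x\|v_x\|<\eta$. For all large $L$ and all $\beta$ with $CL^d\le\beta\le\exp((L^*)^\theta)$, there is a holomorphic function $F_\beta$ on $\cV$ such that
\[
\tr e^{-\beta(H+V)}=e^{-\beta F_\beta(V)} .
\]
It is real for Hermitian $V$, and changing one term $v_x$ changes it by at most $1$.
\end{theorem}
\begin{proof}
For $\ell\ge r$, Lemma~\ref{lem:normal} gives $U^\dagger(H+V)U=E+K+V'$, where $V'=V_0+U^\dagger VU$. Both $K$ and $V'$ have range $\rho=\bigO\ell$. Let $\eta_0$ and $b$ be given by~\eqref{eq:params} for range $\rho$, strength $2J$ and cost $c$. Then $\eta_0$ decreases polynomially in $\ell$, while the strength of $V_0$ is negligible. Fix $\ell$ such that this strength is at most $\eta_0/4$, and put $\eta=\eta_0/4$.

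Write $\beta=\tau\beta'$, with $\tau\in[1,2]$ and $\beta'$ a multiple of $b$. Apply Theorem~\ref{thm:core} to $\tau K$ and $\tau V'$ at inverse temperature $\beta'$, and put $F_\beta(V)=E+F(\tau V')/\tau$. On the connected set of Hermitian $V$, the imaginary part of $\beta F_\beta$ is a fixed multiple of $2\pi$, which we subtract.
\end{proof}

For a translation-invariant Hamiltonian whose terms do not depend on $L$, let $e(H)=\lim_LE_1(H)/L^d$ be the ground state energy density. It is the minimum of the energy density over the translation-invariant states on $\Z^d$, and the minimizers are the translation-invariant ground states~\cite[Section~6.2.7]{BR}.

\begin{corollary}[Analyticity]\label{cor:analytic}
Let $H$, $r$, $\eta$ and $\cV$ be as in Theorem~\ref{thm:main}.
\begin{enumerate}[label=(\alph*)]
\item Suppose that the reference model is a product state and that $L$ is large. Then $V\mapsto E_1(H+V)$ extends holomorphically to $\cV$. The ground state expectation of any observable $O$ supported in a ball of radius $r$ extends holomorphically as well, and is bounded by $2\|O\|/\eta$ on $\frac12\cV$.
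\item For any reference model, suppose that $H$ is translation invariant. Then $V\mapsto e(H+V)$ extends holomorphically to the translation-invariant $V\in\cV$, with $|e(H+V)-e(H)|\le1$. In particular, if $V$ has range $r$ and strength $1$, then the coefficient of $z^k$ in $e(H+zV)$ is at most $\eta^{-k}$ in absolute value for $k\ge1$.
\item Let $H_s$ be a real-analytic family of translation-invariant stable points of bounded range. Then each $H_s$ has a unique translation-invariant ground state $\omega_s$, and $s\mapsto\omega_s(O)$ is real analytic for every local observable $O$.
\end{enumerate}
\end{corollary}
\begin{proof}
For Hermitian $V$ we have $|F_\beta(V)-E_1(H+V)|\le L^d\log q/\beta$. On all of $\cV$ we have $|F_\beta(V)-F_\beta(0)|\le L^d$. A holomorphic function is determined by its values at Hermitian $V$, so Vitali's theorem applies to the limits below.

For (a) we have $L^*=\infty$, so we can let $\beta\to\infty$ at fixed $L$. By the variational principle, the expectation of $O$ in any ground state is the derivative of $E_1(H+V+zO)$ at $z=0$. Only one term varies with $z$, so Cauchy's estimate gives the bound.

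For (b), take $\beta=CL^d$ and let $L\to\infty$ in $F_\beta/L^d$.

For (c), fix $s_0$ and a Hermitian $O$ with translates $O_x$. Apply (b) to $H_{s_0}$ with a large enough $r$. Then $e(H_s+z\sum_xO_x)$ is analytic in $(s,z)$ near $(s_0,0)$. For any translation-invariant ground state $\omega_s$ and real $z$, this function is at most $e(H_s)+z\,\omega_s(O)$, with equality at $z=0$. So $\omega_s(O)$ is its derivative in $z$ at $z=0$.
\end{proof}

\subsection{Computing the ground state energy}

In the next theorem the constants of the family are built into the algorithm. The input is the path of Definition~\ref{def:stable}, which we take to be piecewise linear with rational data. The product state $|0\cdots0\rangle$ counts as a stabilizer code.

\begin{theorem}[Polynomial-time algorithm]\label{thm:alg}
Let $H$ be a stable point of the phase of a reference model that is a stabilizer code. For $\exp(-\frac12(L^*)^\theta)<\varepsilon\le1$, a deterministic classical algorithm computes $E_1(H)$ to additive error $\varepsilon$, in time polynomial in the input size and $1/\varepsilon$. In the phase of a product state this covers all $\varepsilon\in(0,1]$, and the same holds for ground state expectations of observables of bounded range and norm.
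\end{theorem}
\begin{proof}
Bounded $L$ is handled by diagonalization. For large $L$ we first compute the normal form, for a sufficiently large constant $\ell$. The gates, the truncated $j_{yx}$, the $k_x$ and the numbers $\omega(\tilde h_x)$ are needed only to a fixed accuracy. Indeed, the identity of Lemma~\ref{lem:normal} stays exact if we keep the gates unitary and the $j_{yx}$ antisymmetric, and define $V_0$ by~\eqref{eq:V0}. We keep property~\ref{it:update} of Definition~\ref{def:driven} by multiplying $k_x$ on both sides by $1-P_{B_{\lambda\ell}(x)}$. By~\eqref{eq:rel}, a small enough error at most halves the cost. By the Lieb--Robinson bounds, each of these objects is determined to the required accuracy by the path inside a ball of constant radius. So this step takes polynomial time.

Let $\beta$ be a multiple of $b$ of size $C'L^d/\varepsilon$, with $C'$ a large constant, and use the notation of Theorem~\ref{thm:core} for $K+V_0$. Let $\Psi(S)$ be the sum of $\Phi(\cC)$ over the clusters with union $S$. The union of a cluster is a polymer, because a partition into compatible parts can neither cut a member nor separate two incompatible members.

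Put $n_0=\lceil\log|\T|\rceil$. By~\eqref{eq:KP}, the polymers with more than $n_0$ cells contribute at most $|\T|e^{-n_0}\le1$ to $\sum_S|\Psi(S)|$. Together with~\eqref{eq:ratio}, this gives
\[
\Bigl|E_1(H)-E+\frac1\beta\sum_{|S|\le n_0}\Psi(S)\Bigr|\le\frac{2+L^d\log q}\beta\le\frac\varepsilon2 ,
\]
after taking the real part of the sum. By Claim~\ref{cl:count}, the polymers in this sum can be listed in polynomial time. They are small by~\eqref{eq:large}. Hence Lemma~\ref{lem:split}, \eqref{eq:KP} and M\"obius inversion give
\[
\operatorname{Re}\Psi(S)=\sum_{T\subseteq S}(-1)^{|S\setminus T|}\log|Z(T)|,\qquad \bigl|\log|Z(T)|\bigr|\le|T| .
\]

It remains to compute $Z(T)$. Let $A=\bigcup_jA_j$. Some layer contains no cell of $T$. Starting the product there and using~\eqref{eq:X}, we get
\[
Z(T)=\omega\Bigl(\prod_je^{-bX_{A_j}}P_{A\setminus A_j}\Bigr),
\]
because the checks outside $A$ commute with all the factors. This operator acts on $\bigO{n_0}$ sites, so it is a matrix of polynomial size. Expand it in Pauli operators and evaluate $\omega$ on each by Gaussian elimination. Polynomially many bits of precision suffice.

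The same computation applies to $H+tO$ for a local observable $O$ and small $t$. If $D=1$, the gap gives $E_1(H+tO)=E_1(H)+t\langle O\rangle+\bigO{t^2}$. So take $t$ proportional to $\varepsilon$ and compute both energies to precision $t\varepsilon/4$.
\end{proof}

\appendix

\section{Counting polymers}\label{apx:count}

Claim~\ref{cl:count} bounds the width and the number of polymers with $n$ cells. Both bounds come from the fact that a polymer has no isolated piece at any scale.

\begin{proof}[Proof of Claim~\ref{cl:count}]
All balls in this proof are balls in $\T$. Let $S$ be a polymer with $n$ cells. Put $u=15\lambda+3$ and $\mu(r)=\min_{Q\in S}|S\cap B_r(Q)|$.

Suppose that $r\ge1$ and $4r<\diam(S)$, and let $Q\in S$. Then $S\cap B_{2r}(Q)$ is a proper subset of $S$ of width at most $5r$. It is incompatible with the rest of $S$, so some $Q'\in S$ satisfies $2r<\dist(Q,Q')\le(15\lambda+2)r$. The balls $B_r(Q)$ and $B_r(Q')$ are disjoint and lie in $B_{ur}(Q)$. Hence $\mu(ur)\ge2\mu(r)$.

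Let $k\ge0$ be minimal with $4u^k\ge\diam(S)$. Then $\mu(u^j)\ge2^j$ for $0\le j\le k$. In particular $2^k\le n$, and so $\wid(S)\le5n^\alpha$ with $\alpha=\log_2u$.

For $0\le j\le k$, let $S_j$ be a maximal subset of $S$ with pairwise distances greater than $2u^j$. The balls of radius $u^j$ around its cells are disjoint, so $|S_j|\le n2^{-j}$. Let $S_{-1}=S$, and let $S_{k+1}$ consist of the given cell.

For $0\le j\le k+1$, both $S_j$ and $S_{j-1}$ have at most $n_j=n2^{1-j}$ cells. Every cell of $S_{j-1}$ is within distance $4u^j$ of $S_j$. So, given $S_j$, the set $S_{j-1}$ consists of at most $n_j$ cells out of at most $n_j(9u^j)^{d+1}$ candidates. This leaves at most $\bigl(e(9u^j)^{d+1}\bigr)^{n_j}$ choices. The product of these bounds over $j$ is $e^{\bigO n}$, since $\sum_j(j+1)2^{-j}$ converges. There are at most $n$ values of $k$.

This argument also lists $e^{\bigO n}$ candidate sets. To test a candidate, start from singletons and merge incompatible parts for as long as possible. Every merge is forced, so the candidate is a polymer exactly when one part remains.
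\end{proof}

\section{Relative bounds}\label{apx:relative}

Claim~\ref{cl:relative} approximates an adapted family by strictly local terms that act only next to active checks.

\begin{proof}[Proof of Claim~\ref{cl:relative}]
Let $f$ be the decay function and put $r_1=\lfloor L^\zeta\rfloor$. For $1\le r\le r_1$, write
\[
O=\E_{B_r(x)}z_x-\omega(\E_{B_r(x)}z_x),\qquad P'=P_{B_{\lambda r}(x)},\qquad k_x^{(r)}=(1-P')\,O\,(1-P').
\]
By~\eqref{eq:ltqo} we have $POP=0$. Since $z_x$ commutes with $P$, we also have $\|(1-P)OP\|\le f(r)$. Thus $\|OP\|\le f(r)$. Applying~\eqref{eq:ltqo} to $O^2$ gives $\|OP'\|^2=\omega(O^2)\le f(r)^2$. It follows that $\|k_x^{(r)}-O\|\le2f(r)$, and so
\[
\|k_x^{(r)}-z_x+\omega(z_x)\|\le4f(r).
\]
Hence $k_x=k_x^{(R)}$ has all the required properties except possibly the last one.

For that, note that $k_x^{(r+1)}-k_x^{(r)}$ is Hermitian, has norm at most $8f(r)$, and annihilates $P_{B_{\lambda(r+1)}(x)}$. So~\eqref{eq:rel} gives
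\[
\pm\sum_x\bigl(k_x^{(r_1)}-k_x^{(R)}\bigr)\le\sum_{r\ge R}8f(r)\,(2\lambda(r+1)+1)^d\;N .
\]
Moreover, $N\succeq1$ and
\[
\Bigl\|\Sigma(z)-\sum_xk_x^{(r_1)}\Bigr\|\le4L^df(r_1)\le4\sup_{r\ge R}\,(r+1)^{d/\zeta}f(r).
\]
Both coefficients are negligible in $R$, and their sum serves as $\epsilon(R)$.
\end{proof}

\end{document}
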